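\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lessapprox}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\numberwithin{equation}{section}

\begin{document}
\title[Bochner--Riesz means for the Grushin operator]{Sharp Bochner--Riesz estimates for the Grushin operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bochner--Riesz means of the Grushin operator $G=-\Delta_x-|x|^2\Delta_y$ on $\R^n\times\R^m$. In the plane we prove that the critical index on $L^p$ is $\max\{0,\frac43|\frac1p-\frac12|-\frac16\}$ for all $1\le p\le\infty$. Thus the means of every positive order are bounded exactly when $\frac85\le p\le\frac83$, and the Euclidean formula fails. In all higher dimensions we obtain a new necessary condition and determine the index in a larger range of $p$ than that of Chen-Ouhabaz \cite{co} and Niedorf \cite{nie}. Following the approach of Wang-Zhang \cite{wz} to Hermite eigenfunctions, we balance local probabilities against $L^p$ bounds that depend on the location. Long times are handled by Poisson summation and a bilinear estimate. The sharpness follows from Mehler's formula and stationary phase.
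\end{abstract}
\maketitle

\section{Introduction}
Carleson-Sj\"olin \cite{cs} proved that the Bochner--Riesz means of every positive order are bounded on $L^4(\R^2)$. This settled the planar case of the conjecture that the critical index on $L^p(\R^d)$ is
\begin{equation}\label{euc}
\max\{0,\ d\ka-\tfrac12\},\qquad \ka=|\tfrac1p-\tfrac12|.
\end{equation}
See also Fefferman \cite{fef}, H\"ormander \cite{hor}, and Sogge \cite{fio} for compact manifolds. Much less is known for other operators. Lee-Ryu \cite{lr} found that \eqref{euc} is not the right index for Hermite expansions in some range of $p$, and M\"uller-Niedorf-Seeger-Stovall \cite{mnss} recently obtained new bounds on the Heisenberg groups.

The Grushin operator
\[G=-\Delta_x-|x|^2\Delta_y,\qquad (x,y)\in\R^n\times\R^m,\quad d=n+m,\]
is a basic example of a subelliptic operator. It is elliptic away from $\{x=0\}$, and the Fourier transform in $y$ turns it into the Hermite operators
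\[H_\eta=-\Delta_x+|\eta|^2|x|^2,\]
with eigenvalues $(2k+n)|\eta|$, $k=0,1,2,\dots$. We are interested in the critical index
\[\delta_c(p)=\inf\{\delta\ge0:\ (1-G)_+^\delta\ \text{is bounded on}\ L^p(\R^d)\}.\]
Since $G$ is homogeneous under $(x,y)\mapsto(rx,r^2y)$, the $L^p$ norm of $(1-G/R)^\delta_+$ does not depend on $R$.

\subsection{Known estimates}
The index $\delta_c(p)$ is at least \eqref{euc}, see Kenig-Stanton-Tomas \cite{kst} and Martini-M\"uller-Nicolussi Golo \cite{mmn}. Martini-Sikora \cite{ms} for $n\ge m$, and Martini-M\"uller \cite{mm} in general, proved equality for $p=1,\infty$. Chen-Ouhabaz \cite{co} for $n\ge m$, and Niedorf \cite{nie} in general, proved equality for
\begin{equation}\label{old}
\ka\ge\max\{\tfrac1n,\tfrac1{m+1}\}.
\end{equation}
These papers also contain multiplier theorems of H\"ormander type. The range \eqref{old} contains no exponent $1<p<\infty$ if $n\le2$ or $m=1$. In the plane, interpolation gives
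\[\max\{0,2\ka-\tfrac12\}\le\delta_c(p)\le\ka,\]
and to our knowledge the index has not been determined there for any $p\ne1,2,\infty$.

\subsection{Local probabilities}
Wang-Zhang \cite{wz} proved sharp bounds for the $L^2$ mass of a Hermite eigenfunction in a ball, in agreement with the time that a classical particle spends there. For instance, if $(-\Delta+|x|^2)e=Ne$, then
\begin{equation}\label{prob}
\|e\|_{L^2(|x|\le\rho\sqrt N)}\ls\rho^{\frac12}\|e\|_2,\qquad 0<\rho\le1.
\end{equation}
They obtained sharp local $L^p$ bounds by interpolating such estimates with those of Koch-Tataru \cite{kt}, which depend on the distance to the turning points.

We apply this scheme to $L^p\to L^p$ norms. The rays of $G$ are nearly parallel when they cross $\{x=0\}$. In the plane, this makes the Carleson--Sj\"olin $L^4$ bound worse by the factor $\rho^{-1/2}$ at relative distance $\rho$ from that line. On the same set, the local probability improves the $L^2$ bound by the factor $\rho^{1/2}$. The two effects cancel at $p=\frac83$.

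\subsection{Main theorems}
Our main theorem determines the critical index in the plane.

\begin{theorem}\label{plane}
Let $n=m=1$. Then for $1\le p\le\infty$,
\[\delta_c(p)=\max\{0,\ \tfrac43\ka-\tfrac16\}.\]
\end{theorem}

For general $n,m$, let
\[\delta(p)=\max\{0,\ d\ka-\tfrac12,\ (m+\tfrac n3)\ka-\tfrac16\}.\]
In the plane this is the index in Theorem \ref{plane}.

\begin{theorem}\label{high}
For every $m\ge1$ we have
\[\delta_c(p)=\delta(p)=\begin{cases}d\ka-\frac12,& n\ge2,\ \ \ka\ge\frac1{n+1},\\[2pt]
(m+\frac13)\ka-\frac16,& n=1,\ \ \ka\ge\frac18.\end{cases}\]
\end{theorem}

These ranges are larger than \eqref{old} for all $n,m$. The lower bounds in both theorems come from the following result.

\begin{theorem}\label{lower}
For all $n,m\ge1$ and $1\le p\le\infty$, we have $\delta_c(p)\ge\delta(p)$.
\end{theorem}

So the Euclidean formula \eqref{euc} fails whenever $\frac1{6m+2n}<\ka<\frac1{2n}$. The example is close in spirit to that of Lee-Ryu \cite{lr}, but it concentrates at the singular set $\{x=0\}$ and not at the turning points.

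\subsection{Paper structure and proof sketch}
Section 2 contains an $L^4$ estimate for one dimensional multipliers. In Section 3, we reduce the problem to operators that involve one Hermite level for each $\eta$. The upper bounds in Theorems \ref{high} and \ref{plane} are proved in Sections 4 and 5. In Section 6, we prove Theorem \ref{lower}. Section 7 lists some remaining questions.

\noindent\textbf{Proof sketch of Theorem \ref{plane}.} A ray may cross $\{x=0\}$ arbitrarily often, so a short time parametrix is not enough. Poisson summation in the Hermite index writes the operator as an average over the number $j$ of crossings. We prove an $L^4$ bound on average in $j$ and interpolate it with the local $L^2$ bound.

\noindent\textbf{Proof sketch of Theorem \ref{high}.} Hermite eigenfunctions are large near their turning points, but a given $x$ is near the turning point for only a few $\eta$. This gain compensates for the loss in the global Hermite bounds.

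\subsection{Notations}
By duality we take $p\ge2$, so $\ka=\frac12-\frac1p$. We write $X\ls Y$ if $X\le CY$, and $X\approx Y$ if also $Y\ls X$. We write $X\lx Y$ if $X\le C_\ep\la^\ep Y$ for every $\ep>0$. The exponent $M$ can always be taken arbitrarily large. Constants may depend on $n,m,p,\ep,M$ and on finitely many derivatives of the cutoff functions. Hats denote the Fourier transform in $y$. If $\widehat{Af}(x,\eta)=\int a(\eta;x,w)\hat f(w,\eta)dw$, we call $a$ the symbol of $A$.

\section{A bilinear lemma}
The next lemma is a variant of the Carleson--Sj\"olin estimate with one continuous and one discrete time variable. We use the Whitney decomposition of Tao-Vargas-Vega \cite{tvv}, and a localization familiar from local smoothing estimates, see Rogers-Seeger \cite{rs}.

\begin{lemma}\label{bil}
Let $I,\omega$ be intervals with concentric doubles $I^*,\omega^*$. Let $|\omega|\le1$, $K\ge1$, $L\ge J\ge1$ and $b>0$. Let $\Phi_j(x,\zeta)=\varphi(x,\zeta)+j\nu(\zeta)$ be real and smooth on $I^*\times\omega^*$, with
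\begin{gather*}
|\nu''|\approx1,\qquad|\partial_x\partial_\zeta^2\varphi|\approx b,\qquad
|\partial_x^l\partial_\zeta^2\varphi|\ls b|I|^{1-l}\quad(l\ge1),\\
|\partial_\zeta^l\Phi_j|\ls L|\omega|^{2-l}\quad(l\ge2,\ |j|\le J).
\end{gather*}
If $\hat g(K\,\cdot)$ is supported in $\omega$, then for every $\ep>0$,
\[\frac1J\sum_{|j|\le J}\int_I\big\|e^{iK\Phi_j(x,D_y/K)}g\big\|_{L^4(\R)}^4dx\ls(KL)^\ep\frac LJ\big(|I|+b^{-1}\big)\|g\|_4^4.\]
\end{lemma}

\begin{proof}
Norms of functions of $(j,x,y)$ refer to $J^{-1}\sum_{|j|\le J}\int_I\int_\R dy\,dx$.

\noindent\textbf{Step 1: Localization.} Let $\tau$ be a dyadic subinterval of $\omega$ with length $\theta$ and center $\zeta_\tau$. Let $\beta_\tau$ be a bump function equal to 1 on $\tau$ and supported within $\theta/4$ of $\tau$. Let $U_\tau$ be the multiplier $e^{iK\Phi_j(x,\zeta)}\beta_\tau(\zeta)$, where $\zeta=\eta/K$. After subtracting the affine part of $\Phi_j$ at $\zeta_\tau$ and integrating by parts, we see that its kernel is bounded by
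\begin{equation}\label{ker}
CK\theta\big(1+|y-y_\tau|/\ell\big)^{-M},\qquad\ell=\max\{L\theta,(K\theta)^{-1}\},
\end{equation}
where $y_\tau=-\partial_\zeta\Phi_j(x,\zeta_\tau)$. In particular $U_\tau$ is uniformly bounded on $L^4(\R)$ when $\theta\ls(KL)^{-1/2}$. So we may assume $|\omega|\ge(KL)^{-1/2}$.

\noindent\textbf{Step 2: The bilinear estimate.} Let $\tau,\tau'$ have length $\theta$ and distance between $\theta$ and $2\theta$. We claim that for all $h,h'\in L^2(\R)$,
\begin{equation}\label{bil2}
\|U_\tau h\cdot U_{\tau'}h'\|_2^2\ls\frac{|I|+b^{-1}}{J\theta}\|h\|_2^2\|h'\|_2^2.
\end{equation}
Apply Plancherel's theorem in $y$ and fix the total frequency $K\zeta$. We must bound the operator from $L^2(d\eta_1)$ to $L^2(j,x)$ with kernel $e^{iK(\Psi(x,\zeta_1)+j\gamma(\zeta_1))}$, where $\eta_1=K\zeta_1$ and
\[\Psi(x,\zeta_1)=\varphi(x,\zeta_1)+\varphi(x,\zeta-\zeta_1),\qquad\gamma(\zeta_1)=\nu(\zeta_1)+\nu(\zeta-\zeta_1).\]
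Here $\zeta_1$ ranges over an interval on which $|\zeta_1-(\zeta-\zeta_1)|\approx\theta$. Thus
\[|\gamma'|\approx\theta,\qquad|\partial_x\partial_{\zeta_1}\Psi|\approx b\theta,\qquad|\partial_x^l\partial_{\zeta_1}\Psi|\ls b\theta|I|^{1-l}.\]
Majorize the indicator of $I$ by a bump function and that of $[-J,J]$ by Fej\'er weights. With $r=K(\gamma(\zeta_1)-\gamma(\zeta_1'))$, integration by parts in $x$ bounds the kernel of $T^*T$ by
\[C|I|\,(1+b|I||r|)^{-2}\big(1+J\,\mathrm{dist}(r,2\pi\mathbb Z)\big)^{-2}.\]
Since $|dr|\approx\theta\,d\eta_1'$, its integral in $\eta_1'$ is at most $C|I|(J\theta)^{-1}(1+(b|I|)^{-1})$. Schur's test gives \eqref{bil2}.

\noindent\textbf{Step 3: Summation.} Let $g_\tau$ be the part of $g$ with $\zeta\in\tau$, and let $u_\tau=U_\tau g_\tau$. At each scale $\theta$ we have $\sum_\tau\|g_\tau\|_4^4\ls\|g\|_4^4$. Indeed, for smooth cutoffs this follows by interpolation between $L^2$ and $L^\infty$, and the Hilbert transform is bounded on $L^4$.

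Take a Whitney decomposition of $\omega\times\omega$, stopped at a scale $\theta_0\approx(KL)^{-1/2}$. It consists of pairs as in Step 2 at $O(\log 2KL)$ scales, and of equal or adjacent pairs at the scale $\theta_0$. At each scale the sets $\tau+\tau'$ have bounded overlap. So it suffices to bound $\sum_{\tau,\tau'}\|u_\tau u_{\tau'}\|_2^2$ at one scale. By Step 1, the equal or adjacent pairs contribute $O(|I|\|g\|_4^4)$.

For a separated pair, tile $\R$ by intervals $Y$ of length $(KL)^\ep L\theta$. We have $y_{\tau'}=y_\tau+O(L\theta)$. By \eqref{ker}, on $y_\tau+Y$ we may replace $g_\tau,g_{\tau'}$ by their restrictions to the concentric triple of $Y$. The errors are at most $(KL)^{-M}$ times translates of their maximal functions, so they are negligible. Now \eqref{bil2} and H\"older's inequality on each triple give
\[\|u_\tau u_{\tau'}\|_2^2\ls\frac{|I|+b^{-1}}{J\theta}(KL)^\ep L\theta\,\big(\|g_\tau\|_4^4+\|g_{\tau'}\|_4^4\big).\]
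Summing over the pairs completes the proof.
\end{proof}

\section{The spectral projection operator}
\subsection{Reduction to the degenerate region}
We shall prove the following local estimate.

\begin{proposition}\label{local}
Let $B_0=\{|x|,|y|\le C_1\}$ be a fixed box, let $\la$ be large, and let $\chi$ belong to a bounded subset of $C_0^\infty(-1,1)$. Then
\[\|1_{B_0}\chi(\sqrt G-\la)1_{B_0}\|_{p\to p}\lx\la^{\delta(p)}\]
in each of the following cases:
\begin{enumerate}[\rm(a)]
\item $n\ge2$ and $\ka\ge\frac1{n+1}$;
\item $n=1$ and $\ka>\max\{\frac18,\frac1{3m+2}\}$;
\item $n=m=1$ and $p=\frac83$.
\end{enumerate}
\end{proposition}

We first deduce the upper bounds in Theorems \ref{plane} and \ref{high}. Recall that $G$ has Gaussian heat kernel bounds and finite propagation speed for its control distance, see \cite{ros,ms}. For $|t|\ge1$, the Fourier transform of $(1-r^2)_+^\delta$ is a sum of $e^{\pm it}$ times symbols of order $-1-\delta$. A dyadic decomposition in $t$ gives
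\[(1-r^2)_+^\delta=F_0(r)+\sum_{\la=2,4,\dots}\la^{-\delta}F_\la(\la r),\qquad F_\la(r)=\phi_\la(r-\la)+\phi_\la(-r-\la).\]
Here $F_0$ is an even Schwartz function, so $F_0(\sqrt G)$ is bounded on $L^p$. The $\phi_\la$ are bounded in the Schwartz class, with Fourier support in $\frac12\le|t|\le2$. By homogeneity it suffices to prove
\begin{equation}\label{goal}
\|F_\la(\sqrt G)\|_{p\to p}\lx\la^{\delta(p)}.
\end{equation}
We only need \eqref{goal} in cases (a), (b), (c). In the plane we then interpolate between $p=2,\frac83,\infty$. For $n=1$ and $m\ge2$, the endpoint $\ka=\frac18$ follows by interpolating $L^2$ with exponents $\ka\downarrow\frac18$.

The kernel of $F_\la(\sqrt G)$ at $(x,y;w,v)$ vanishes unless $|x-w|\le2$ and $|y-v|\le2(|w|+2)$. So it suffices to consider functions supported in one box
\[\{|x-x_0|\le1,\ |y-y_0|\le1+|x_0|\}.\]

\noindent\textbf{Case 1: $|x_0|$ is larger than a fixed large constant.} After dilating $y$ by $|x_0|$, the operator $G$ is uniformly close to $-\Delta$ in $C^\infty$ on a large ball around the box. By the short time parametrix \cite[Lemma 5.1.3]{fio}, the kernel of $F_\la(\sqrt G)$ is
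\[\la^{\frac{d-1}2}\sum_\pm a_\pm e^{\pm i\la\,\mathrm{dist}}+O(1).\]
Here dist is the Riemannian distance, and the $a_\pm$ are bounded in $C^\infty$ and supported where $\mathrm{dist}\approx1$. Stein's oscillatory integral theorem bounds the $L^p$ norm of such an operator by $C\la^{\max\{d\ka-1/2,\,(d-1)\ka/2\}}$. For $d=2$ and $2\le p\le4$, the Carleson--Sj\"olin theorem gives the bound $\lx1$. See \cite[Section 2.2]{fio} for both results. These bounds imply \eqref{goal} on such boxes.

\noindent\textbf{Case 2: $|x_0|$ is bounded.} Translating in $y$, we only need to estimate $1_{B_0}F_\la(\sqrt G)1_{B_0}$. On $[0,\infty)$ write $F_\la$ as a sum of terms $(1+|\mu-\la|)^{-M}\chi_\mu(r-\mu)$, where $\mu\in\mathbb Z$ and $\chi_\mu$ is as in Proposition \ref{local}. The terms with bounded $\mu$ map $L^2$ to $L^\infty$, because $e^{-G}$ does. Proposition \ref{local} applies to the others, and \eqref{goal} follows.

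\subsection{Frequency decomposition}
As in \cite{mm,nie}, we decompose according to the size of the Hermite index. Insert $1=\sum_T\beta(|\eta|/\la T)$, where $\beta\in C_0^\infty(\frac12,2)$ and $T\in2^{\mathbb Z}$. The dilation $(x,y)\mapsto(Tx,T^2y)$ turns the $T$-th piece of $\chi(\sqrt G-\la)$ into
\[A_{K,T}=\chi\big(T(\sqrt G-K)\big)\,\beta(|D_y|/K),\qquad K=\la/T,\]
and it turns $B_0$ into a box $B_T$ of volume $\approx T^{n+2m}$. Since $G\ge|D_y|$, this piece vanishes unless $K\gtrsim1$.

We call $A_{K,T}$ \emph{admissible} if $T\ge10$, $K\gtrsim1$ and $KT$ is large. In this definition $\beta$ may range over a bounded subset of $C_0^\infty(\frac14,4)$. A piece with $T<10$ is a sum of $O(1/T)$ admissible operators $A_{K',10}$ with $K'\approx K$.

For admissible $K,T$, let $\Pi_{K,T}$ be the joint spectral projection onto
\[|\sqrt G-K|\le1/T,\qquad K/4\le|\eta|\le4K.\]
For each $\eta$, at most one eigenvalue $E^2=(2k+n)|\eta|$ lies in this window, and then $2k+n\approx K$. The set $\Omega$ of $\eta$ for which there is one is a union of spherical shells. They have thickness $O(1/T)$, and their radii are separated by $\gtrsim1$.

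\begin{lemma}\label{loc}
Let $A=A_{K,T}$ be admissible, $\la=KT$, $\ep>0$, and $\mathcal B=\{|x|\le\la^\ep,\ |y|\le\la^\ep T\}$. Then $\|A\|_{p\to p}\ls1+\|1_{\mathcal B}A1_{\mathcal B}\|_{p\to p}$.
\end{lemma}

\begin{proof}
Let $H=-\Delta+|x|^2$ and $V_\eta e(x)=|\eta|^{n/4}e(|\eta|^{1/2}x)$. The symbol of $A$ is the kernel of
\[a(\eta)=V_\eta\,\chi\big(T(\sqrt{|\eta|H}-K)\big)\beta(|\eta|/K)\,V_\eta^{-1}.\]
Each $\eta$-derivative of the middle factor costs $O(T)$. A derivative of $V_\eta$ produces $O(K^{-1})$ times $x\cdot\nabla+\frac n2$. The latter is quadratic in the creation and annihilation operators. So it changes the Hermite index by at most 2, and has norm $O(K)$ on indices $O(K)$.

Thus $\|\partial_\eta^\alpha a\|_{2\to2}\ls T^{|\alpha|}$, and both $\partial_\eta^\alpha a$ and its adjoint have range in the span of the eigenfunctions of $H_\eta$ with index $O(K)$. On this span, each factor $x$ or $D_x/K$ costs $O(1)$ in $L^2$. Hence $\|(1+|x|)^Me\|_\infty\ls K^{n/2}\|e\|_2$ there. Integrating by parts in $\eta$, we bound the kernel of $A$ by
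\[CK^d\big(1+|x|+|w|+|y-v|/T\big)^{-M}.\]
The lemma follows from Schur's test and translation invariance in $y$.
\end{proof}

\subsection{Local estimates for the Hermite eigenfunctions}
Let $K,T$ be admissible, and put
\[\sigma=1-|\eta|^2|x|^2/K^2,\qquad s_0=K^{-2/3}.\]
For dyadic $s\gtrsim s_0$, let $\mathcal D^\pm_s$ be the layer where $\pm\sigma\approx s$. The smallest layer also contains $\{|\sigma|\le s_0\}$.

Let $\eta\in\Omega$, and let $e$ be a normalized eigenfunction of $H_\eta$ in the window. After rescaling, the estimates of Koch-Tataru \cite{kt}, also recalled in \cite[Section 1.1]{wz}, say that for $\ka\ge\frac1{n+1}$,
\begin{equation}\label{KT}
\begin{aligned}
\|e\|_{L^p(\mathcal D_s^+)}&\ls K^{n\ka-\frac12}s^{\frac{n\ka-1}2},\\
\|e\|_{L^p(\mathcal D_s^-)}&\ls K^{n\ka-\frac12}s^{\frac{n\ka-1}2}(s/s_0)^{-M}.
\end{aligned}
\end{equation}
Using $K$ instead of $E$ in $\sigma$ is harmless, since $E/K=1+O(1/KT)$. For $n=1$ and $p=\infty$, the first estimate is the classical bound $|e|\ls s^{-1/4}$.

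\begin{lemma}\label{bern}
If $\hat u$ is supported where $\eta\in\Omega$ and $|\sigma|\ls s$, with $s\gtrsim s_0$, then
\[\|u\|_p\ls(sK^m/T)^\ka\,\|\hat u\|_{L^2_\eta L^p_x}.\]
\end{lemma}

\begin{proof}
For fixed $x$, the relevant $\eta$ lie in a shell of radius $\approx K$ and thickness $O(sK)$, where $sK\gtrsim1$. It meets $\Omega$ in a set of measure $O(sK^m/T)$. Apply Bernstein's inequality in $y$, and then Minkowski's inequality.
\end{proof}

\section{Proof of Theorem \ref{high}}
\subsection{A spectral cluster estimate}
We claim that in cases (a) and (b), for admissible $K,T$,
\begin{equation}\label{cluster}
\|\Pi_{K,T}\|_{2\to p}\ls K^{\delta(p)}T^{-\ka}.
\end{equation}
Let $u$ be in the range of $\Pi_{K,T}$, with $\|u\|_2=1$. For $\ka\ge\frac1{n+1}$, split $\hat u$ into layers. Lemma \ref{bern} and \eqref{KT} give
\[\|u\|_p\ls K^{d\ka-\frac12}T^{-\ka}\sum_{s\ls1}s^{\frac{(n+2)\ka-1}2}\ls K^{d\ka-\frac12}T^{-\ka}.\]
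This proves case (a), and case (b) for $p=\infty$.

Now let $n=1$ and $\ka_0=\frac1{m+2}$. By interpolation, it suffices to treat $\frac1{3m+2}<\ka\le\ka_0$. If $K\approx1$, then Lemma \ref{bern} gives the claim directly, so let $K$ be large. We split the range of $x$ into three parts.

\noindent\textbf{Part (1): $|x|\le K^{-1/3}$.} Here $|e|\ls1$, so Lemma \ref{bern} with $s=1$ gives the bound
\[(K^m/T)^\ka K^{-\frac1{3p}}=K^{\delta(p)}T^{-\ka}.\]

\noindent\textbf{Part (2): $|x|\ge10$.} Here $\|e\|_{L^p}\ls K^{-M}$ by \eqref{KT}, and Lemma \ref{bern} gives a better bound.

\noindent\textbf{Part (3): $|x|\approx\rho$, with $K^{-1/3}\le\rho\ls1$.} By \eqref{prob} and Plancherel's theorem,
\begin{equation}\label{mass}
\|u\|_{L^2(|x|\ls\rho)}\ls\rho^{\frac12},\qquad\|u\|_{L^2(|x|\ls\rho,\ |y-y_0|\ls1)}\ls(\rho/T)^{\frac12}.
\end{equation}
For the second estimate, multiply $u$ by a Schwartz function of $y-y_0$ with compact Fourier support. Then use the Cauchy--Schwarz inequality and the fact that $\Omega$ meets each unit ball in measure $O(1/T)$. The same estimates hold for $u_1=K^{-1}(G-K^2)u$.

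Let $p_0$ correspond to $\ka_0$, so that $p_0=\frac{2(d+1)}{d-1}$. On a fixed box $Q$ with a neighborhood $Q^*$ where $G$ is elliptic, Sogge's estimate \cite{sogge88,ktz} states that for $\mu\ge1$,
\[\|h\|_{L^{p_0}(Q)}\ls\mu^{\frac{m\ka_0}2}\big(\|h\|_{L^2(Q^*)}+\mu^{-1}\|(G-\mu^2)h\|_{L^2(Q^*)}\big).\]
Tile $\{|x|\approx\rho\}$ by boxes $Q$ of size $\rho$ in $x$ and $\rho^2$ in $y$. Rescaling this estimate with $\mu=K\rho$, we get
\[\|u\|_{L^{p_0}(Q)}\ls(K\rho)^{\frac{m\ka_0}2}\rho^{-(1+2m)\ka_0}\big(\|u\|_{L^2(Q^*)}+\|u_1\|_{L^2(Q^*)}\big).\]
By \eqref{mass}, the $\ell^{p_0}$ norm over $Q$ of the last factor is $O(\rho^{1/2}T^{-\ka_0})$. Hence
\[\|u\|_{L^{p_0}(|x|\approx\rho)}\ls\big(K^{\frac m2}\rho^{-m}T^{-1}\big)^{\ka_0}.\]
Interpolation with the first estimate in \eqref{mass} gives
\[\|u\|_{L^p(|x|\approx\rho)}\ls K^{\frac{m\ka}2}T^{-\ka}\rho^{\frac{1-(3m+2)\ka}2}.\]
The exponent of $\rho$ is negative. So the sum over dyadic $\rho\ge K^{-1/3}$ is $O(K^{\delta(p)}T^{-\ka})$, which proves \eqref{cluster}.

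\subsection{Proof of Proposition \ref{local} in cases (a) and (b)}
There are $O(\log\la)$ nonzero pieces with $T\ge10$. For these, Lemma \ref{loc}, H\"older's inequality on $\mathcal B$ and \eqref{cluster} give
\[\|A_{K,T}\|_{p\to p}\lx K^{\delta(p)}T^{(m-1)\ka}\ls\la^{\delta(p)}.\]
Indeed, $(m-1)\ka\le\delta(p)$ holds in case (a), and in case (b) it is equivalent to $\ka\ge\frac18$.

For $T<10$, orthogonality over the $O(1/T)$ windows gives $\|A_{K,T}\|_{2\to p}\ls T^{-1/2}K^{\delta(p)}$. By H\"older's inequality on $B_T$,
\[\|A_{K,T}1_{B_T}\|_{p\to p}\ls\la^{\delta(p)}T^{(n+2m)\ka-\frac12-\delta(p)}.\]
The exponent of $T$ is $m\ka$ in case (a) and $\frac13((3m+2)\ka-1)$ in case (b). Both are positive, so we can sum over $T$. \qed

\section{Proof of Theorem \ref{plane}}
It remains to prove case (c) of Proposition \ref{local}. Let $n=m=1$ and $p=\frac83$, so $\ka=\frac18$. We treat the pieces with $T\ge\la^{-\ep}$ in Section 5.1 and the sum of the others in Section 5.2.

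We use the classical asymptotics of the Hermite functions \cite{aw,muc}. In our scaling, the normalized eigenfunction of $H_\eta$ with eigenvalue $E^2=(2k+1)|\eta|$ is
\begin{equation}\label{wkb}
e(x)=\Big(\frac{2|\eta|}\pi\Big)^{\frac12}(E^2-\eta^2x^2)^{-\frac14}\Big[\cos\Big(S(x)-\frac{k\pi}2\Big)+O\big(k^{-1}\sigma_E^{-3/2}\big)\Big]
\end{equation}
when $\sigma_E=1-\eta^2x^2/E^2\ge Ck^{-2/3}$, where
\[S(x)=\int_0^x\sqrt{E^2-\eta^2t^2}\,dt.\]

\subsection{The admissible operators}
The pieces with $T\ge\la^{-\ep}$ split into $O(\la^\ep\log\la)$ admissible operators, each with $KT\ls\la^{1+\ep}$. So let $A=A_{K,T}$ be admissible, and now write $\la=KT$. By Lemma \ref{loc} it suffices to prove that
\[\|1_{\mathcal B}A1_{\mathcal B}\|_{p\to p}\ls\la^{C\ep}.\]
By symmetry we take $\eta>0$.

\noindent\textbf{Step 1: Remove the turning points.} The symbol of $A$ is $c(\eta)e(x)e(w)$, where $|c|\ls1_\Omega$. Let $\vartheta\in C_0^\infty(\frac12,2)$ be a Littlewood-Paley function. Let $e^\flat$ be the main term of \eqref{wkb} multiplied by $\sum_s\vartheta(\sigma/s)$, where $s$ is dyadic and $CK^{-1/2}\le s\le1$. For a function $h$ of $x$ and $\eta\in\Omega$, put
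\[[h]=\sum_{s,\pm}s^{\frac12}\sup_{\mathcal D_s^\pm}|h|.\]
By \eqref{KT} and \eqref{wkb}, we have $[e]+[e^\flat]\ls1$ and
\[[e-e^\flat]\ls\sum_{s\ls K^{-1/2}}s^{\frac14}+\sum_{s\gtrsim K^{-1/2}}\big(K^{-1}s^{-\frac54}+s^{\frac14}(s/s_0)^{-M}\big)\ls K^{-\frac18}.\]
For fixed $\eta$, the layer $\mathcal D_s^\pm$ has length $O(s)$. So by Lemma \ref{bern}, an operator with symbol $c(\eta)h_1(x,\eta)h_2(w,\eta)$ has $L^2\to L^p$ norm $O((K/T)^{1/8}[h_1][h_2])$. H\"older's inequality on $\mathcal B$ costs $\la^{C\ep}T^{1/8}$. Therefore we may replace $e$ by $e^\flat$ in both variables.

We now fix the layers $s$ for $x$ and $s'$ for $w$. There are $O(\log^2\la)$ choices. We may assume that $K$ is large, since otherwise $e^\flat=0$.

\noindent\textbf{Step 2: Apply Poisson summation.} Let $q_s(x)=\vartheta(\sigma/s)(E^2-\eta^2x^2)^{-1/4}$. The symbol under consideration is
\[\frac\eta\pi\beta\Big(\frac\eta K\Big)\sum_k\chi(T(E-K))q_s(x)q_{s'}(w)\big[\cos(S(x)-S(w))+(-1)^k\cos(S(x)+S(w))\big].\]
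The summand, with $(-1)^k=e^{i\pi k}$, is a smooth compactly supported function of real $k$. Apply Poisson summation and substitute $k=\frac12(E^2/\eta-1)$, so that $dk=E\,dE/\eta$. The symbol becomes a linear combination, with bounded coefficients, of
\begin{equation}\label{poisson}
\int\chi(T(E-K))\,\beta(\eta/K)E\,q_s(x)q_{s'}(w)\,e^{i(\pm S(x)\pm S(w)+\pi jE^2/2\eta)}dE,\qquad j\in\mathbb Z.
\end{equation}
On the support we have $|x|,|w|\ls1$ and $Ks,Ks'\ge1$. Hence $\partial_E^lS=O(1)$ for $l\ge1$, and each $E$-derivative of the amplitude costs $O(T)$. The last term in the phase has $E$-derivative $\approx j$. Integrating by parts, we see that the terms with $|j|>J=\la^\ep T$ add up to $O(\la^{-M})$. They have kernel $O(\la^{-M})$ and are negligible on $\mathcal B$. The output on $|x|\le\la^{-100}$ is also negligible, since the remaining kernel is $O(\la^2)$.

The integral in $E$ is over an interval of length $O(1/T)$. Fix $E$ and the signs, and let $W_j$ be the operator whose symbol is the integrand of \eqref{poisson} without the factor $\chi$. By Minkowski's and H\"older's inequalities, it suffices to prove, for dyadic $\la^{-100}\le\rho\ls1$, that
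\begin{equation}\label{Wgoal}
\Big(\frac1J\sum_{|j|\le J}\|W_jf\|_{L^p(|x|\approx\rho)}^p\Big)^{\frac1p}\lx\|f\|_p.
\end{equation}

\noindent\textbf{Step 3: Estimate one block.} Let $s_*=\min\{s,s'\}$ and let $c_0$ be a small constant. Decompose $\zeta=\eta/K$ smoothly into intervals $\omega$ of length $c_0s_*$. Divide $\{|x|\approx\rho\}$ into intervals $I$ of length $\approx c_0\rho s$, and the range of $w$ into intervals $I'$ of length $c_0s'$. Consider a block $I\times I'\times\omega$ that meets the support of the symbol. With $E_0=E/K$, we have $E_0^2-\zeta^2x^2\approx s$ and $E_0^2-\zeta^2w^2\approx s'$ on the doubled block.

The amplitude is $O((ss')^{-1/4})$. So the $L^2$ norm of the block is at most
\begin{equation}\label{L2block}
C(ss')^{-\frac14}|I|^{\frac12}|I'|^{\frac12}\approx\rho^{\frac12}(ss')^{\frac14}.
\end{equation}
This is the gain from the local probability.

For the $L^4$ norm, note that each $\zeta$-derivative of the amplitude costs $O(s_*^{-1})$. Expand it in a Fourier series in $\zeta$ on $\omega^*$. The coefficients decay rapidly, uniformly in $x,w$, and the exponentials act as translations in $y$. So we may replace the amplitude by $(ss')^{-1/4}$ times a bump function of $\zeta$. For fixed $w$, the phase is $K\Phi_j$ with
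\begin{gather*}
\varphi(x,\zeta)=\pm S_0(x,\zeta)\pm S_0(w,\zeta),\qquad\nu(\zeta)=\frac{\pi E_0^2}{2\zeta},\\
S_0(x,\zeta)=\int_0^x\sqrt{E_0^2-\zeta^2t^2}\,dt.
\end{gather*}
A direct calculation gives
\begin{equation}\label{curv}
\partial_x\partial_\zeta^2S_0=-E_0^2x^2(E_0^2-\zeta^2x^2)^{-\frac32},\qquad|\partial_\zeta^lS_0(x,\zeta)|\ls s^{\frac32-l}\quad(l\ge2),
\end{equation}
and the second estimate holds at $w$ with $s'$ in place of $s$. Thus Lemma \ref{bil} applies with
\[b=\rho^2s^{-\frac32},\qquad L=Js_*^{-\frac12},\qquad|I|+b^{-1}\ls\rho^{-2}s.\]
Using Minkowski's and H\"older's inequalities in $w$, we bound the $L^4$ norm of the block, averaged in $j$ as in \eqref{Wgoal}, by
\begin{equation}\label{L4block}
\lx(ss')^{-\frac14}|I'|^{\frac34}\big(s_*^{-\frac12}\rho^{-2}s\big)^{\frac14}\approx\rho^{-\frac12}(s')^{\frac12}s_*^{-\frac18}.
\end{equation}
Since $\frac38$ is the midpoint of $\frac12$ and $\frac14$, interpolation between \eqref{L2block} and \eqref{L4block} bounds the $L^p$ norm of the block by
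\begin{equation}\label{Lpblock}
\lx s^{\frac18}(s')^{\frac38}s_*^{-\frac1{16}}.
\end{equation}
The powers of $\rho$ have cancelled.

\noindent\textbf{Step 4: Sum the blocks.} Each $\omega$ occurs in $O(1)$ blocks, and each $I$ occurs with $O(s/s_*)$ intervals $\omega$. Let $P_\omega$ be smooth frequency projections in $y$, adapted to $\omega^*$ and equal to 1 on $\omega$. Interpolation between $L^2$ and $L^\infty$ gives
\[\sum_\omega\|P_\omega f\|_p^p\ls\|f\|_p^p,\qquad\Big\|\sum_\omega P_\omega h_\omega\Big\|_p\ls\Big(\sum_\omega\|h_\omega\|_p^{p'}\Big)^{\frac1{p'}}.\]
Apply the second inequality on each $I$. Passing from $\ell^{p'}$ to $\ell^p$ costs $(s/s_*)^{1/4}$. Then sum over $I$ using \eqref{Lpblock} and the first inequality. The left side of \eqref{Wgoal} is
\[\lx(s/s_*)^{\frac14}s^{\frac18}(s')^{\frac38}s_*^{-\frac1{16}}\|f\|_p=s_*^{\frac1{16}}\max\{s,s'\}^{\frac38}\|f\|_p.\]
This proves \eqref{Wgoal}.

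\subsection{The low frequencies}
In the original variables, the remaining operator is $\chi(\sqrt G-\la)\beta_0(D_y/\la_1)$, where $\beta_0\in C_0^\infty(\R)$ and $\la_1\approx\la^{1-\ep}$. We estimate it on $B_0$. Here $\sigma_E\approx1$ and $k\approx\la^2/|\eta|\gtrsim\la$. The symbol is a sum over $O(\la/|\eta|)$ values of $k$, and $|e(x)e(w)|\ls|\eta|/\la$. So the errors in \eqref{wkb} contribute $O(\la^{-1})$ to the symbol.

Apply Poisson summation to the main term as in Step 2. The derivative of $\pi jE^2/2|\eta|$ in $E$ now has size $|j|\la/|\eta|\gtrsim|j|\la^\ep$. So the terms with $j\ne0$ add up to $O(\la^{-M})$. All these errors have bounded kernels and are harmless on $B_0$. We are left with
\[\frac1\pi\beta_0(\eta/\la_1)\int\chi(E-\la)\frac{E\cos(S(x)-S(w))}{(E^2-\eta^2x^2)^{1/4}(E^2-\eta^2w^2)^{1/4}}\,dE.\]
The multiplier $\beta_0(D_y/\la_1)$ is uniformly bounded on $L^p$. So we may replace it by a bump function of $\zeta=\eta/\la$ supported in a small fixed interval $\omega$ around 0.

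Fix $E$. The identity in \eqref{curv} shows that $|\partial_x\partial_\zeta^2S_0|\approx\rho^2$ for $|x|\approx\rho\ls1$ and $\zeta\in\omega^*$. Thus Step 3 applies with $K=\la$ and $s=s'=J=L=1$. We take $\nu(\zeta)=\zeta^2$ in Lemma \ref{bil} and keep only the term $j=0$. The $L^2$ and $L^4$ norms on $|x|\approx\rho$ are $O(\rho^{1/2})$ and $\lx\rho^{-1/2}$, so the $L^p$ norm is $\lx1$. The region $|x|\le\la^{-100}$ is negligible as before. Summing over $\rho$ and integrating in $E$, we finish the proof of Proposition \ref{local}. \qed

\section{Proof of the sharpness}
In this section, we prove Theorem \ref{lower}. Suppose that $(1-G)_+^\delta$ is bounded on $L^p$, where $p\ge2$ and $\delta\ge0$. Then $\|(R-G)_+^\delta\|_{p\to p}\ls R^\delta$ for all $R>0$.

\subsection{The kernel}
Let $\chi(r)=\int e^{-itr}\psi(t)dt$, where $\psi\in C_0^\infty$ is supported near 1 and $\psi(1)=1$. The Fourier transform of $(-r)_+^\delta$ is smooth and nonzero away from the origin. So there is a Schwartz function $\chi_1$ with $\chi(r)=\int\chi_1(r')(r'-r)_+^\delta dr'$. Let $\beta_0\in C_0^\infty(\R^m)$ be supported near 0, with $\beta_0(0)=1$. For large $\la$, the operator
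\[A=\chi\Big(\frac{G-\la^2}{2\la}\Big)\beta_0(D_y/\la)\]
therefore satisfies
\begin{equation}\label{up}
\|A\|_{p\to p}\ls\la^{-\delta}\int|\chi_1(r')|(\la^2+2\la r')_+^\delta dr'\ls\la^\delta.
\end{equation}
By Mehler's formula, its kernel at $z=(x,y)$, $z'=(w,v)$ is a nonzero constant times
\[\la^{m+\frac n2}\iint e^{i\la\Phi}\Big(\frac{|\zeta|}{\sin t|\zeta|}\Big)^{\frac n2}\psi(t)\beta_0(\zeta)\,dt\,d\zeta,\]
where
\[\Phi=\frac t2+\zeta\cdot(y-v)+\frac{|\zeta|\big((|x|^2+|w|^2)\cos t|\zeta|-2x\cdot w\big)}{2\sin t|\zeta|}.\]
The phase is smooth near $\zeta=0$. At $z=0$ and $z'=(e_1,0)$, it equals
\[\frac t2+\frac1{2t}-\frac{t|\zeta|^2}6+O(|\zeta|^4),\]
which has a nondegenerate critical point at $(t,\zeta)=(1,0)$. Take the supports of $\psi$ and $\beta_0$ small. By stationary phase, near this pair of points the kernel is
\begin{equation}\label{kernel}
\la^{\frac{d-1}2}e^{i\la\phi(z,z')}\big(a(z,z')+O(\la^{-1})\big),
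\end{equation}
where $a$ is smooth and nonzero, and $\phi$ is the critical value of $\Phi$.

Write $x=(x_1,x')$ and $w=(w_1,w')$. Direct differentiation gives
\[2\partial_t\Phi=1-|\nabla_x\Phi|^2-|\zeta|^2|x|^2,\qquad|\nabla_{x'}\Phi|\ls|x'|+|w'|,\]
and $\partial_{x_1}\Phi$ is close to $-1$. Evaluating at the critical point, we obtain
\begin{equation}\label{eik}
\partial_{x_1}\phi=-1+O(|x|^2+|w'|^2),\qquad|\nabla_{x'}\phi|\ls|x'|+|w'|,\qquad|\nabla_y\phi|\ls1.
\end{equation}

\subsection{The examples}
Let $c$ be a small constant. We test $A$ on $f=e^{-i\la\phi(0,\cdot)}1_Y$ and evaluate on a set $B$, chosen so that
\begin{equation}\label{flat}
\la|\phi(z,z')-\phi(0,z')+x_1|\ls c,\qquad z\in B,\ z'\in Y.
\end{equation}
Then \eqref{kernel} gives $|Af|\gtrsim\la^{(d-1)/2}|Y|$ on $B$, and \eqref{up} implies
\[\la^{\frac{d-1}2}|Y|^{1-\frac1p}|B|^{\frac1p}\ls\la^\delta.\]

\noindent\textbf{Case 1: Point concentration.} Let $B=\{|z|\le c/\la\}$ and $Y=\{|z'-(e_1,0)|\le c\}$. Then \eqref{flat} holds, and we recover the known condition $\delta\ge d\ka-\frac12$.

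\noindent\textbf{Case 2: Tube concentration.} With $\rho=\la^{-1/3}$, let
\begin{align*}
B&=\{|x_1|\le c\rho,\ |x'|\le c\rho^2,\ |y|\le c\rho^3\},\\
Y&=\{|w_1-1|\le c,\ |w'|\le\rho,\ |v|\le c\}.
\end{align*}
Then \eqref{flat} follows from \eqref{eik}. Since $|B|\approx\rho^{2n-1+3m}$ and $|Y|\approx\rho^{n-1}$, we get
\[\delta\ge\frac{d-1}2-\frac{n-1}3\Big(1-\frac1p\Big)-\frac{2n-1+3m}{3p}=\Big(m+\frac n3\Big)\ka-\frac16.\]
This proves Theorem \ref{lower}, and completes the proofs of Theorems \ref{plane} and \ref{high}. \qed

\section{Further discussions}
The following questions are not answered here.
\begin{enumerate}[(i)]
\item \textbf{The remaining exponents.} When $d\ge3$, we do not determine $\delta_c(p)$ outside the ranges of Theorem \ref{high}. For $n\ge2$, it is natural to ask whether the Euclidean formula holds for $\frac1{2n}\le\ka<\frac1{n+1}$. By Theorem \ref{lower}, it fails just below this interval.
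\item \textbf{Endpoint estimates.} Our upper bounds lose a factor $\la^\ep$, so they say nothing about strong or weak type bounds at $\delta=\delta_c(p)$.
\item \textbf{Square functions and local smoothing.} In the plane, one may ask whether Stein's square function estimate and local smoothing for $e^{it\sqrt G}$ hold on $L^{8/3}$ with an arbitrarily small loss.
\end{enumerate}

\end{document}
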